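\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cR}{\mathcal R}
\newcommand{\n}{\mathbf n}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\title{Freezing into metastable stripes for hyperbolic and parabolic Allen--Cahn equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Allen--Cahn equation and its damped hyperbolic variation in a rectangle of size $L$, with Neumann boundary conditions, starting from independent signs on hexagonal cells. For these data we prove the freezing law predicted by Barros, Krapivsky and Redner. With probability tending to one, the solution is trapped in a pattern of straight stripes exactly when an interface of the initial configuration crosses the rectangle. In a square, the probability of stripes tends to $\frac12-\frac{\sqrt3}{2\pi}\log\frac{27}{16}=0.3558\ldots$ We also identify the positions of the transition layers. Measured in layer widths, the cells may be as small as a power of $\log L$ in the hyperbolic case, of order $\log\log L$ in the parabolic case, and of fixed size in the parabolic case with subquadratic wells. The proof shows that the fractal shape of percolation interfaces makes thin necks widen faster than the equation can erode them. For the hyperbolic equation, a weighted energy estimate replaces the comparison principle.
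\end{abstract}

\section{Introduction}

\subsection{Metastable stripes in phase ordering}
The competition between two equally stable phases is described by the \emph{Allen--Cahn equation} \cite{AC}
\begin{equation}\label{par}
u_t=\Delta u-f(u),\qquad f=F',
\end{equation}
where the potential $F$ usually satisfies
\begin{equation}\label{hypF}
F\in C^3,\qquad F(\pm1)=F'(\pm1)=0,\qquad F''(\pm1)>0,\qquad F>0\ \text{ elsewhere}.
\end{equation}
We take the width of a transition layer as the unit of length. A domain of size $L$ then corresponds to the usual small parameter $\varepsilon=1/L$.

On an interval, patterns with well separated layers last for a time exponentially large in $L$, as shown by Carr--Pego \cite{CP} and Fusco--Hale \cite{FH}. Folino, Lattanzio and Mascia \cite{FLM} proved the same for the \emph{hyperbolic Allen--Cahn equation}
\begin{equation}\label{hyp}
\tau u_{tt}+g(u)u_t=\Delta u-f(u).
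\end{equation}
Their main examples are the damped wave equation, $g\equiv1$, and the model with relaxation, $g=1+\tau f'$. These theorems concern solutions that start close to a metastable pattern.

In the plane, interfaces move by curvature. For \eqref{par} this is classical \cite{ESS,Ilm}, and it has been extended to small random data in \cite{HLR}. For \eqref{hyp} it was proved by Hilhorst and Nara \cite{HN} for constant damping, and in \cite{FLM2} for radial solutions. Curvature removes every closed interface in a time of order $L^2$. In a rectangle, what can remain is a family of straight stripes, that is, a one-dimensional metastable pattern. The question addressed here is how often a disordered state ends in such a pattern.

Simulations of the Ising model at zero temperature give stripes in about one third of the runs \cite{SKR}. Barros, Krapivsky and Redner \cite{BKR} argued that the domains form a critical percolation configuration whose topology is then preserved by the dynamics. They predicted an exact value for the probability of stripes, valid for any curvature-driven coarsening of a non-conserved scalar field. Numerical evidence for \eqref{par} is given in \cite{OKR}. To our knowledge, the prediction has not been proved for either equation.

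If the number of domains is fixed and the layer width tends to zero, preservation of topology follows from convergence to the curvature flow. The prediction, however, concerns many small domains. A crossing then passes through many necks that are only one cell wide. The two sides of a neck attract each other, and a single rupture can change the outcome. For \eqref{hyp} there is the further difficulty that the comparison principle fails in general.

\subsection{Presentation of the main result}
Tile the plane by the regular hexagons, called \emph{cells}, centred at the points of $\ell(\Z+e^{i\pi/3}\Z)$. We work with homogeneous Neumann conditions in
\[
R=(0,L)\times(0,L_2),\qquad L=n\ell,\quad n\in\mathbb N,\quad L_2\in\sqrt3\,\ell\,\mathbb N .
\]
All limits are taken along sequences with $n\to\infty$ and with $L_2/L$ converging to a positive number. The cell size $\ell\ge100$ may depend on $n$. \emph{With high probability} means with probability tending to one.

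Give independent signs $\pm1$, with equal probabilities, to the cells that meet $R$. Extend the resulting function $\omega$ to the plane by reflection in the sides of $R$. The initial conditions are
\begin{equation}\label{data}
u(\cdot,0)=\varrho*\omega,\qquad\text{and, for \eqref{hyp},}\quad u_t(\cdot,0)=0,
\end{equation}
where $\varrho$ is a fixed smooth radial probability density supported in the unit disc.

The edges between cells of opposite sign form disjoint simple curves, the \emph{interfaces}. They determine a \emph{final pattern} $U:R\to\{\pm1\}$, according to three mutually exclusive cases.
\begin{itemize}
\item Suppose that $N\ge1$ interfaces $\Gamma_1,\dots,\Gamma_N$ join the bottom of $R$ to its top. They cut $R$ into regions $R_0,\dots,R_N$, numbered from left to right. The cells of $R_j$ that border these interfaces have a common sign $\omega_j$, and these signs alternate. We set
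\[
h_j:=\frac{|R_0|+\dots+|R_{j-1}|}{L_2},\qquad U:=\omega_j\quad\text{for }h_j<x_1<h_{j+1}.
\]
\item If some interface joins the left side to the right side, $U$ is defined in the same way, with horizontal stripes.
\item Otherwise the cells of one sign cross $R$ in both directions, and $U$ is identically equal to that sign.
\end{itemize}
We say that the solution \emph{freezes until time $T$} if, for every $\delta>0$, with high probability
\begin{equation}\label{freeze}
|u(x,t)-U(x)|\le\delta\qquad\text{for}\quad L^2\log^3L\le t\le T,
\end{equation}
at all points $x$ at distance at least $\delta L$ from the jumps of $U$. The time $T$ may depend on $\delta$.

\begin{thm}\label{main}
Let $F(u)=\frac12(1-u^2)^2$. For every $\tau_0>0$ there exist $M,\eta>0$ with the following property. Let $0<\tau\le\tau_0$, and let $g$ be a smooth function such that
\begin{equation}\label{hypg}
|g-1|+|g'|\le\eta\quad\text{on }[-M,M].
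\end{equation}
If $\ell\ge\log^{16}L$, then the solution of \eqref{hyp}, \eqref{data} freezes until time $L^3/\log^7L$.
\end{thm}

This covers the damped wave equation for every $\tau$, and the model with relaxation for small $\tau$. In the parabolic case the cells can be smaller and the stripes are shown to last longer.

\begin{thm}\label{main2}
Let $u$ be the solution of \eqref{par}, \eqref{data}.
\begin{itemize}
\item[(i)] If $F$ satisfies \eqref{hypF}, there exist $C,c>0$ such that, for $\ell\ge C\log\log L$, the solution freezes until time $e^{c\delta L}$.
\item[(ii)] If $F(u)=|1-u^2|^\vartheta$ with $1<\vartheta<2$, there exists $\ell_0$ such that, for $\ell\ge\ell_0$, the solution freezes until time $+\infty$.
\end{itemize}
\end{thm}

In part (ii), the equation and the law of the data can be kept fixed while $L\to\infty$.

Map the limit of the rectangles $R/L$ conformally onto the upper half-plane, so that its left and right sides go to $[0,\lambda]$ and $[1,\infty]$, with $0<\lambda<1$. Set
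\[
W(\lambda):=\frac{\sqrt3}{2\pi}\,\lambda\;{}_3F_2\Bigl(1,1,\tfrac43;\tfrac53,2;\lambda\Bigr).
\]

\begin{cor}\label{cor}
In each of the above cases, the probabilities of freezing into horizontal and into vertical stripes tend to $W(\lambda)$ and $W(1-\lambda)$. The widths of the stripes, divided by $L$, are bounded away from zero in probability. In particular, for a square,
\[
\mathbb P\bigl(u(\cdot,L^2\log^3L)\text{ changes sign}\bigr)\longrightarrow\frac12-\frac{\sqrt3}{2\pi}\log\frac{27}{16}=0.3558\ldots
\]
\end{cor}

These are the values predicted in \cite{BKR}. They do not depend on $\tau$, $g$ or $F$.

\begin{rem}
Our data supply the percolation structure, and we prove that the equation preserves it. For potentials satisfying \eqref{hypF}, we do not treat cells of fixed size. Heuristically, the initial topology should not be preserved in that case. There are straight channels one cell wide and about $\log n$ cells long, and for $\ell\ll\log\log L$ these should collapse before the influence of their ends is felt. For \eqref{hyp}, general positive damping and an exponentially long lifetime also remain open.
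\end{rem}

The strategy of the proof is as follows. We erode the initial positive phase by a distance $a$ and let its boundary move by curvature. This gives nested sets $K_t^a$, which we call \emph{cores}. Percolation interfaces have dimension $7/4$, so they lose most of their length as they straighten, while the area between neighbouring curves is conserved. We deduce that, up to logarithms, the gap between two cores is everywhere at least $(\ell t)^{1/3}$ at time $t\le L^2$. On the other hand, a weighted energy estimate shows that, under \eqref{hyp}, the opposite phase can enter a core only to a depth $t^{1/3}$, again up to logarithms. By passing to a slightly smaller core at each dyadic time, we keep $u$ close to $1$ on a core until its boundary is straight.

The paper is organized as follows. Section~\ref{prel} recalls the facts on percolation that we need and studies the cores. Section~\ref{dyn} contains the energy estimate and the proof of Theorem~\ref{main}. Section~\ref{comp} treats the parabolic equation.

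\section{Preliminaries}\label{prel}
The letters $C,c$ denote positive constants independent of $n$, $\ell$ and the signs.

\subsection{Percolation interfaces}
In this subsection lengths are measured in units of $\ell$. We regard the signs in $R$ as part of an independent family of signs on all cells, that is, of critical site percolation on the triangular lattice.

\begin{prop}[Known results]\label{known}\
\begin{itemize}
\item[(a)] {\rm(Smirnov \cite{Smi}, Dub\'edat \cite{Dub}; see \cite{ShW}.)} The probability that positive cells cross $R$ horizontally but not vertically tends to $W(\lambda)$.
\item[(b)] {\rm(See Smirnov--Werner \cite{SW}.)} Fix $\delta\in(0,1)$ and consider an annulus of radii $\delta n$ and $n$. As $n\to\infty$, it is crossed by an interface with probability at most $C\delta^c+o(1)$, and by four disjoint arcs of interfaces with probability at most $C\delta^{6/5}+o(1)$.
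\item[(c)] {\rm(Holden--Li--Sun \cite[Theorem 1.4]{HLS}, with the two-arm exponent of \cite{SW}.)} Let $\Omega$ be a smooth Jordan domain with two marked boundary points. In $k\Omega$, give the signs $+1$ and $-1$ to the two boundary arcs, and call the interface joining the marked points the exploration path. There are numbers $\xi_k=k^{-7/4+o(1)}$ such that this path, scaled by $1/k$ and run so that each edge takes time $\xi_k$, converges in law in the uniform topology to a continuous curve as $k\to\infty$.
\end{itemize}
\end{prop}

Lower bounds on the length of percolation paths go back to Aizenman and Burchard \cite{AB}. We need a bound with an explicit exponent that holds for all arcs at once.

\begin{lem}\label{tort}
With high probability, for every dyadic integer $k\le n$, every arc of an interface in $\overline R$ with length $\sigma$ has diameter at most $C(k\log n+k^{-2/3}\sigma)$.
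\end{lem}

\begin{proof}
Call an arc \emph{short} if it has at most $k^{5/3}$ edges. Fix a rectangle $Q$ and two opposite sides. We first show that a short arc joins these sides inside $kQ$ with probability tending to zero as $k\to\infty$.

Choose a smooth convex domain $\Omega$ that cuts across $Q$ and separates the two sides. Mark two boundary points outside $Q$, so that the two components of $Q\cap\partial\Omega$ receive opposite signs. An arc joining the two sides of $kQ$ contains a subarc of diameter at least $ck$ that runs between inner cells of $k\Omega$, from a positive boundary cell to a negative one. The positive cells along this subarc are connected to the positive boundary, and the negative ones to the negative boundary. Hence the subarc is part of the exploration path. If it is short, it is traversed in time $k^{5/3-7/4+o(1)}\to0$. By Proposition~\ref{known}(c), this has probability tending to zero.

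Now tile the plane by boxes of sides $k$ and $\sqrt3k$. Call a box \emph{bad} if a short arc joins it to the boundary of the concentric box three times as large. Such an arc crosses one of four rectangles, so a box is bad with probability $p_k\to0$. The boxes split into $25$ classes, within each of which these events are independent and the triple boxes are disjoint.

A given box belongs to at most $C^j$ connected families of $j$ boxes. At least half of a given family is bad with probability at most $2^jp_k^{j/50}$. Fix $k_0$ so that $2Cp_k^{1/50}\le e^{-3}$ for $k\ge k_0$. By a union bound, with high probability, for every dyadic $k\in[k_0,n]$ at least half of the boxes are good in every connected family of $j\ge\log n$ boxes that meets $\overline R$.

An arc of diameter $D\ge Ck\log n$ meets such a family with $j\ge cD/k$. It therefore contains at least $j/50$ disjoint subarcs that are not short, and $\sigma\ge cDk^{2/3}$. For $k<k_0$ the statement follows from $D\le\sigma$.
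\end{proof}

\begin{lem}\label{wide}
The total length of the interfaces joining opposite sides of $R$ is $o(n^2)$ in probability. Moreover,
\[
\lim_{\delta\to0}\limsup_{n\to\infty}\mathbb P\bigl(N\ge1\text{ and }\min_j|R_j|\le\delta n^2\bigr)=0,
\]
and the same holds for horizontal stripes.
\end{lem}

\begin{proof}
By Proposition~\ref{known}(b), a given edge lies on such an interface with probability tending to zero, uniformly in the edge. This proves the first claim.

Call a height $y\in[L_2/4,3L_2/4]$ \emph{narrow} if two different curves, among the $\Gamma_j$ and the vertical sides of $R$, meet the line $x_2=y$ within distance $\delta n$ of each other. Two such interfaces give four arcs that reach a distance $cn$. Covering the line by $C/\delta$ discs, we see that $y$ is narrow with probability at most $C\delta^{1/5}+C\delta^c+o(1)$. By Markov's inequality, outside an event whose probability has a bound of the same form, at least half of these heights are not narrow. At each of them the line contains a segment of $R_j$ of length $\delta n$. Thus $|R_j|\ge\delta nL_2/4$ for all $j$.
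\end{proof}

\subsection{The cores and their separation}
After reflection, we work on the torus $\T=\R^2/(2L\Z\times2L_2\Z)$. The reflections preserve the tiling, so the interfaces are disjoint simple closed curves in $\T$. The non-contractible ones come from the interfaces that join opposite sides of $R$.

Round all corners in the same symmetric way, so that the curves become smooth, move by at most $\ell/50$, and have curvature at most $10/\ell$. The signed distance to the rounded curves, positive on the positive side, is smooth where its modulus is less than $\ell/10$. Truncate it at $\pm\ell/11$, and let $\theta(x,t)$ be the solution of the level set equation for motion by curvature with this initial datum \cite{ES}. The function $\theta$ is continuous. For $|a|\le\ell/12$, its level set $\{\theta=a\}$ consists of disjoint curves $\Gamma^a_t$ that move by curvature and start as the parallel curves of the rounded interfaces. By the theorems of Gage--Hamilton and Grayson \cite{GH,Gr1,Gr2}, a contractible curve stays smooth until it shrinks to a point, and a non-contractible one stays smooth for ever. The \emph{cores} are
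\[
K^a_t:=\{\theta(\cdot,t)\ge a\},\qquad|a|\le\ell/12 .
\]
By \eqref{data},
\begin{equation}\label{start}
u(\cdot,0)=1\quad\text{on the $\ell/100$-neighbourhood of }K_0^{\ell/20}.
\end{equation}

Let $s$ and $\varkappa$ denote arclength and curvature on $\Gamma^a_t$. Let $J$ be the normal component of the derivative of this curve with respect to $a$. Linearizing the flow gives
\[
J_t=J_{ss}+\varkappa^2J,\qquad J(\cdot,0)=1 .
\]
Hence $m(t):=\min J(\cdot,t)$ is nondecreasing, and $|\nabla\theta|=1/J$ on the curve. The next lemma turns a lower bound on length into a pointwise lower bound on $J$. Its proof uses the method of moduli of continuity of Andrews and Clutterbuck \cite{ACl}.

\begin{lem}\label{stretch}
Let $X_0(\sigma)$, $\sigma\in\R$, be the lift of $\Gamma_0^a$ to the plane, parametrized by arclength. Suppose that
\begin{equation}\label{chord}
|X_0(\sigma)-X_0(\sigma')|\le\Lambda+\mu|\sigma-\sigma'|\qquad\text{for all }\sigma,\sigma' .
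\end{equation}
Then, as long as the curve exists,
\[
\frac1{m(t)}\le\mu+\frac{\Lambda}{\sqrt{I(t)}},\qquad I(t):=\int_0^tm^2 .
\]
\end{lem}

\begin{proof}
Since $\partial_t(J\,ds)=J_{ss}\,ds$, we can extend $\sigma$ to positive times by $\sigma_s=J$ and $\sigma_t=J_s$. With $\sigma$ as the parameter, the lifted curve $X(\sigma,t)$ satisfies
\[
|X_\sigma|=1/J,\qquad X_t=J^2X_{\sigma\sigma}.
\]
Let $y$ be the component of $X$ along any unit vector, and set
\[
\varphi(r,t):=\mu r+\Lambda\operatorname{erf}\bigl(r/\sqrt{8I(t)}\bigr),\qquad r\ge0 .
\]
Then $\varphi_{rr}\le0$ and $\varphi_t=2m^2\varphi_{rr}$. For $\epsilon>0$ and $r=\sigma-\sigma'\ge0$, consider
\[
Z:=y(\sigma,t)-y(\sigma',t)-\varphi(r,t)-\epsilon(r+t).
\]
The function $y$ is periodic up to a linear term, whose slope has modulus at most $\mu$. By this fact and \eqref{chord}, a positive supremum of $Z$ over a compact time interval would be attained at a point with $r>0$ and $t>0$. At that point $y_{\sigma\sigma}(\sigma)\le\varphi_{rr}$ and $-y_{\sigma\sigma}(\sigma')\le\varphi_{rr}$. Therefore
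\[
0\le Z_t\le2m^2\varphi_{rr}-\varphi_t-\epsilon<0,
\]
which is impossible. So $Z\le0$. Letting $\epsilon\to0$ and $r\to0$ gives $y_\sigma\le\mu+\Lambda/\sqrt{2\pi I}$.
\end{proof}

\begin{prop}\label{cores}
There exist $C_1,c_1>0$ such that, for each $\delta>0$, the following holds with high probability.
\begin{itemize}
\item[(i)] Let $k\le n/\log^2n$ be a dyadic integer, and let $t\ge t_k:=C_1\ell^2k^2\log^2n$. For $-\ell/12\le a<b\le\ell/12$, the core $K^a_t$ contains the $c_1(b-a)k^{2/3}$-neighbourhood of $K^b_t$.
\item[(ii)] At time $t_*:=L^2\log^2n$, the core $K^{\ell/12}_{t_*}$ contains the set $S_\delta$ of points of $\{U=1\}$ at distance at least $\delta L$ from the jumps of $U$.
\end{itemize}
\end{prop}

\begin{proof}
(i) Take $\ell$ as the unit of length, and assume the conclusion of Lemma~\ref{tort}. We claim that every curve $\Gamma^a_0$ satisfies \eqref{chord} with
\begin{equation}\label{Lm}
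\Lambda=C_2k\log n,\qquad\mu=C_2k^{-2/3},
\end{equation}
for some constant $C_2\ge1$. A parallel curve stays within distance $1$ of its interface and has comparable arclength, so it suffices to consider the interface itself. A contractible interface consists of at most four reflected copies of a curve in $\overline R$, and the claim follows from Lemma~\ref{tort}. For a non-contractible interface, let $S$ be the length of its part in $\overline R$. An arc of length $\sigma$ of its lift consists of at most $2+\sigma/S$ reflected copies of arcs in $\overline R$. Since $k\log n=o(n)$, Lemma~\ref{tort} applied to the whole part in $\overline R$ gives $k\log n\le k^{-2/3}S$. Summing the bounds for the pieces proves the claim.

We now show by induction that $m(t_k)\ge k^{2/3}/(2C_2)$, if the curve still exists at time $t_k$. This is clear for $k=1$. If it holds for $k/2$, then $I(t_k)\ge c\,t_kk^{4/3}/C_2^2$. Lemma~\ref{stretch} and \eqref{Lm} give $1/m(t_k)\le2C_2k^{-2/3}$, provided $C_1$ is large.

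For $t\ge t_k$ we conclude that $|\nabla\theta|\le2C_2k^{-2/3}$ on $\{|\theta|<\ell/12\}$, except at the finitely many points where a curve is disappearing. This proves (i).

(ii) A contractible curve loses area at the rate $2\pi$, so it disappears by time $CL^2$. Suppose first that $U$ is constant. Then all curves disappear. The region exterior to all of them contains the crossing cells, so $K^{\ell/12}_{t_*}=\T$ if $U\equiv1$.

Otherwise, suppose that the stripes are vertical, and consider the curve at level $\ell/12$ that comes from $\Gamma_j$. By symmetry and embeddedness, its part in $\overline R$ remains an arc $\gamma$ that meets the bottom and the top orthogonally and avoids the other sides. Its total curvature is zero, so the area to its left is constant. By Lemma~\ref{wide}, this area is $h_jL_2+o(L^2)$, uniformly in $j$. The length $S(t)$ of $\gamma$ satisfies $S'=-\int\varkappa^2\,ds$ and
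\[
S-L_2=-\int\gamma\cdot\gamma_{ss}\,ds\le CL\Bigl(S\int\varkappa^2\,ds\Bigr)^{1/2}.
\]
Hence $S'\le-c(S-L_2)^2/(L^2S)$. Since $S(0)\le CnL$, we have $S\le2L_2$ after a time $CL^2\log n$, and then $S(t_*)-L_2\le CL/\log^2n$. So at time $t_*$ the arc lies within distance $o(L)$ of the line $x_1=h_j$. The core is bounded by these arcs and lies on their positive side, which proves (ii).
\end{proof}

\section{Dynamics near the cores}\label{dyn}
A \emph{moving set} is a family of closed sets $K_t\subset\T$ bounded by finitely many disjoint smooth curves that move by curvature, each curve being discarded once it has shrunk to a point. The cores are moving sets, and so is a fixed union of parallel strips. We write $d(x,t):=\dist(x,K_t)$. Once $K_t$ is empty, there will be nothing to prove.

\subsection{Functions of the distance}
The inequality \eqref{heat} below is a form of the one used by Evans, Soner and Souganidis \cite{ESS}. A subscript $\alpha$ denotes differentiation along the vector $\alpha$.

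\begin{lem}\label{distl}
Let $\phi\in C^2(\R)$ be even and nonincreasing on $[0,\infty)$, and let $\psi:=\phi(d)$. When a curve disappears, $\psi$ can only jump down. Between these times it is locally Lipschitz, and semiconvex in $x$. At almost every point with $d>0$, setting $\n:=\nabla d$, we have $\psi_t\le|\phi'|/d$ and, for every unit vector $\alpha$,
\begin{align}
\psi_{\alpha\alpha}&\ge\phi''(\alpha\cdot\n)^2+\frac{\phi'}d\bigl(1-(\alpha\cdot\n)^2\bigr),\label{d1}\\
\psi_{\alpha\alpha}-\psi_t&\ge\Bigl(\phi''+\frac{\phi'}d\Bigr)(\alpha\cdot\n)^2.\label{d2}
\end{align}
In particular, in the sense of distributions,
\begin{equation}\label{heat}
\Delta\psi-\psi_t\ge\phi''(d).
\end{equation}
\end{lem}

\begin{proof}
The first assertions follow from $\psi(x,t)=\max_{y\in K_t}\phi(|x-y|)$. By Alexandrov's theorem, $\psi$ is twice differentiable in $x$ almost everywhere, and the singular part of its Hessian is nonnegative.

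Fix such a point $(x,t)$, at which $\psi_t$ also exists. Let $\gamma(s,\cdot)$ be the moving boundary curve, with $s$ the arclength at time $t$ and with $\gamma(0,t)$ the point nearest to $x$. The function $\psi(x',t')-\phi(|x'-\gamma(s,t')|)$ has a minimum at $(x',s,t')=(x,0,t)$. Differentiation in $t'$ gives $\psi_t=-\phi'\,\n\cdot\gamma_{ss}$. The second derivative in $(x',s)$ along any direction $(\alpha,\beta)\in\R^2\times\R$ gives
\[
\psi_{\alpha\alpha}\ge\phi''(\alpha\cdot\n)^2+\frac{\phi'}d(\alpha\cdot\gamma_s-\beta)^2+\beta^2\psi_t .
\]
The choice $\alpha=0$ bounds $\psi_t$, and $\beta=0$ gives \eqref{d1}. For \eqref{d2}, take $\beta=\pm1$ with the sign of $\alpha\cdot\gamma_s$, and use $(1-|\alpha\cdot\gamma_s|)^2\le(\alpha\cdot\n)^2$. Adding \eqref{d1} with $\alpha=\n$ and \eqref{d2} with $\alpha\perp\n$ gives \eqref{heat}. Inside $K_t$, that inequality reduces to $\phi''(0)\le0$.
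\end{proof}

For $w\ge1$, let $\rho$ be the probability density on $\R^2$ proportional to $\sech^3(|x|/w)$. We define
\begin{equation}\label{weights}
\psi:=\sech(d/w),\qquad\widetilde\psi:=\max\{\psi_t,-w^{-2}\psi\},\qquad\zeta:=\rho*\psi,\qquad b:=\rho*\widetilde\psi,
\end{equation}
where the convolutions are in $x$ only.

\begin{lem}\label{wl}
We have $c\psi\le\zeta\le C\psi$, $\ |\nabla\zeta|\le\zeta/w$, and $|D^2\zeta|+|b|+w|\nabla b|\le Cw^{-2}\zeta$. Moreover, for every unit vector $\alpha$,
\begin{equation}\label{wineq}
\zeta_{\alpha\alpha}-b\ge\frac{\zeta_\alpha^2}{4\zeta}-Cw^{-2}\zeta^2,\qquad\Delta\zeta-b\ge w^{-2}(\zeta-C\zeta^2).
\end{equation}
\end{lem}

\begin{proof}
For $\phi(r)=\sech(r/w)$ we have
\[
\frac{|\phi'|}r\le\frac{\phi}{w^2},\qquad\phi''=\frac{\phi-2\phi^3}{w^2},\qquad\phi''+\frac{\phi'}r\ge\frac1{w^2}\Bigl(\frac\phi4-9\phi^2\Bigr).
\]
The last bound is checked separately for $r\ge2w$ and $r\le2w$. In particular $|\widetilde\psi|\le w^{-2}\psi$. Also $|\nabla\psi|\le\psi/w$, so that $\rho*\psi$ is comparable to $\psi$, and $\rho*\psi^2\le C\zeta^2$. The bounds on $D^2\zeta$ and $\nabla b$ follow by differentiating $\rho$.

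Inequality \eqref{d2} remains true with $\widetilde\psi$ in place of $\psi_t$: where $\widetilde\psi=-w^{-2}\psi$, it follows from \eqref{d1}. Therefore, in the sense of distributions,
\[
\psi_{\alpha\alpha}-\widetilde\psi\ge\frac{\psi_\alpha^2}{4\psi}-9w^{-2}\psi^2,\qquad\Delta\psi-\widetilde\psi\ge w^{-2}(\psi-2\psi^2).
\]
We convolve with $\rho$ and use the Cauchy--Schwarz inequality $\zeta_\alpha^2\le\zeta\cdot\rho*(\psi_\alpha^2/\psi)$.
\end{proof}

\subsection{Energy estimates}
For the rest of this section we are in the setting of Theorem~\ref{main}, so $f(u)=2u^3-2u$. Constants may depend on $\tau_0$ and $\varrho$, but not on $\tau$ or $g$. The effective friction of a layer is the weighted average $\frac34\int_{-1}^1g(r)(1-r^2)\,dr$ found in \cite{FLM}. Rescaling time by this factor changes $\tau_0$ and $\eta$ by bounded factors. We may thus assume that
\begin{equation}\label{norm}
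\int_{-1}^1\bigl(g(r)-1\bigr)(1-r^2)\,dr=0 .
\end{equation}
We use the notation
\begin{gather*}
v:=u_t,\qquad p:=|\nabla u|,\qquad z:=1-u^2,\qquad G:=\Delta u-f(u)=\tau v_t+gv,\\
e:=\tfrac12(p^2+z^2),\qquad E:=e+\tfrac12\tau v^2,\\
E_1:=\tau^2v_t^2+\tau vv_t+\tfrac12gv^2+\tau|\nabla v|^2,\qquad D:=v^2+\tau v_t^2+|\nabla v|^2 .
\end{gather*}
Where $|g-1|\le1/4$, we have
\begin{equation}\label{E1}
c\,(v^2+G^2+\tau|\nabla v|^2)\le E_1\le CD .
\end{equation}
A function $\chi>0$ on $\T$ is a \emph{slow weight} if $|\nabla\chi|\le\mu_0\chi$, where $\mu_0$ is a small constant depending only on $\tau_0$.

\begin{lem}\label{apriori}
There exists $M$ such that, if \eqref{hypg} holds with $\eta$ small, the solution is global and smooth, and at all times
\begin{equation}\label{M}
\|u\|_{C^{1/2}}\le M,\qquad\int_B(E+E_1)\le M\quad\text{for every unit disc }B.
\end{equation}
Moreover, for every slow weight $\chi$,
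\begin{equation}\label{second}
\int\chi\,\partial_tE_1\le-c\int\chi D+C\int\chi v^2 .
\end{equation}
\end{lem}

\begin{proof}
Assume \eqref{M} on an initial time interval. We derive the same bounds with a constant independent of $M$, provided $\eta$ is small in terms of $M$. The lemma then follows by continuity and by local well-posedness in $H^2\times H^1$.

For small $\beta>0$, set $E_0:=E+\beta\tau uv+\beta\int_0^urg(r)\,dr$, so that $E_0\ge\frac12E-C$. Multiplying \eqref{hyp} by $v+\beta u$ gives
\[
\partial_tE_0+(g-\beta\tau)v^2+\beta\bigl(p^2+uf(u)\bigr)=\dv\bigl((v+\beta u)\nabla u\bigr).
\]
Let $\chi_0:=e^{-\mu_0\dist(x,x_0)}$. Since $uf(u)\ge u^4-1$, we obtain
\begin{equation}\label{first}
\frac d{dt}\int\chi_0E_0+c\int\chi_0(E_0+v^2)\le C .
\end{equation}
Thus $u$ is bounded in $H^1(B)$, and $f'(u)$ in $L^4(B)$, independently of $M$.

Next, differentiate \eqref{hyp} in time and multiply by $v+2\tau v_t$. This gives
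\begin{multline*}
\partial_tE_1+(2g-1)\tau v_t^2+|\nabla v|^2\\
=\dv\bigl((v+2\tau v_t)\nabla v\bigr)-g'v^2\bigl(\tfrac12v+2\tau v_t\bigr)-f'(u)v\,(v+2\tau v_t).
\end{multline*}
Against a slow weight, the divergence contributes at most $C\mu_0\int\chi D$. The last two terms are at most $\frac18\tau v_t^2+C(v^2+\eta^2v^4+f'(u)^2v^2)$. On each unit disc, the inequality $\|v\|_{L^4}^2\le C\|v\|_{L^2}\|v\|_{H^1}$ yields
\[
\int_Bf'(u)^2v^2\le C\|v\|_{L^2(B)}\|v\|_{H^1(B)},\qquad\eta^2\int_Bv^4\le C\eta^2M\|v\|^2_{H^1(B)} .
\]
Summing over a covering by unit discs, we obtain \eqref{second} if $\eta^2M$ is small.

Adding a small multiple of \eqref{second} to \eqref{first} shows that $\int\chi_0(E+E_1)\le C$. By \eqref{E1} and elliptic regularity, $u$ is bounded in $H^2(B)\subset C^{1/2}(B)$.
\end{proof}

Bounded stationary solutions satisfy Modica's inequality $p\le z$ \cite{Mod}. We need a version of it with a linear error term. Set
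\[
q:=p-z,\qquad\xi:=\tfrac12(p^2-z^2).
\]
With subscripts $\pm$ denoting positive and negative parts, we have
\begin{equation}\label{qxi}
\xi_+\le p\,q_+,\qquad q^2\le2\xi_-+q_+^2 .
\end{equation}

\begin{lem}\label{modica}
For every slow weight, $\displaystyle\int\chi\,q_+^2\le C\int\chi\,G^2$.
\end{lem}

\begin{proof}
Let $y:=(1-\Delta)^{-1}G$. By \eqref{E1} and \eqref{M}, $y$ is bounded. Testing its equation with $\chi y$ gives
\[
\int\chi\,(y^2+|\nabla y|^2)\le C\int\chi\,G^2 .
\]
The function $\tilde u:=u+y$ satisfies $\Delta\tilde u=f(u)+y$, so $\nabla\tilde u$ is bounded. Define
\[
H:=\Delta\tilde u-f(\tilde u)=y+f(\tilde u-y)-f(\tilde u),\qquad\tilde q:=|\nabla\tilde u|-1+\tilde u^2 .
\]
Then $|H|+|\nabla H|+|\tilde q-q|\le C(|y|+|\nabla y|)$. Kato's inequality gives $\Delta|\nabla\tilde u|\ge(6\tilde u^2-2)|\nabla\tilde u|-|\nabla H|$. Adding the identity
\[
\Delta(\tilde u^2)=2|\nabla\tilde u|^2-4\tilde u^2(1-\tilde u^2)+2\tilde uH,
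\]
we find
\[
\Delta\tilde q\ge2(1+\tilde u^2+\tilde q)\,\tilde q-|\nabla H|-C|H| .
\]
Testing with $\chi\tilde q_+$ gives $\int\chi\tilde q_+^2\le C\int\chi(H^2+|\nabla H|^2)$, and the lemma follows.
\end{proof}

The next lemma uses \eqref{norm} to treat the non-constant part of the damping.

\begin{lem}\label{damp}
There exist vector fields $Y$ and $\cR$ such that $(g-1)v\nabla u=\partial_tY+\cR$, with $|Y|\le Ce$ and
\[
|\cR\cdot\nabla\zeta|\le C\eta\sqrt D\,\bigl(|q|\,|\nabla\zeta|+p\,|\zeta_\alpha|\bigr),
\]
where $\alpha$ is a unit vector orthogonal to $\nabla u$.
\end{lem}

\begin{proof}
Let $\Theta(u):=\int_{-1}^u(g(r)-1)(1-r^2)\,dr$. By \eqref{norm}, $|\Theta|\le C\eta z^2$ for $|u|\le1$. Set
\[
Y:=\frac{\Theta(u)\nabla u}{\max\{p,z/2\}}\quad\text{if }|u|<1,\qquad Y:=0\quad\text{otherwise}.
\]
This is a locally Lipschitz function of $(u,\nabla u)$. There are three cases.

If $|u|\ge1$, then $p\le q$ and $|\cR|\le\eta|v|q$.

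If $|u|<1$ and $p\le z/2$, then $z\le2|q|$ and $|\cR|\le C\eta z(|v|+|\nabla v|)$.

If $|u|<1$ and $p>z/2$, then
\[
\cR=(g-1)\,v\,q\,\frac{\nabla u}p-\frac{\Theta}p\,v_\alpha\,\alpha,\qquad\frac{|\Theta|}p\le C\eta p .\qedhere
\]
\end{proof}

We can now prove the estimate that replaces the comparison principle. Combining the local energy and momentum identities in this way is modelled on Ilmanen's monotonicity formula \cite{Ilm}. The estimate involves no bound on the curvature of $\partial K_t$, and no information on the shape of the solution away from $K_t$.

\begin{prop}\label{avoid}
There exist $\eta,w_0,c,C>0$ with the following property. Let $K_t$, $t\ge t_0$, be a moving set, let $w\ge w_0$, and define
\[
\cH(t):=\int_\T\sech(d/w)\,(E+E_1)\,dx .
\]
Suppose that $\cH(t_0)\le c/w$ and $u(\cdot,t_0)>0$ on $K_{t_0}$. Then, for $t_0\le t\le t_0+w^3$,
\[
\cH(t)\le C\,\cH(t_0),\qquad|u(\cdot,t)-1|^6\le C\,\cH(t_0)\quad\text{on }K_t .
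\]
\end{prop}

\begin{proof}
We use the weights \eqref{weights}. Set $\Pi:=\tau v\nabla u+Y$, so that $|\Pi|\le CE$. Multiplying \eqref{hyp} by $v$ and by $\nabla u$, we get
\begin{align*}
\partial_tE&=\dv(v\nabla u)-gv^2,\\
v\nabla u&=\dv(\nabla u\otimes\nabla u)-\nabla\bigl(e-\tfrac12\tau v^2\bigr)-\partial_t\Pi-\cR .
\end{align*}
For a small constant $\beta>0$, define
\[
\cI:=\int\bigl\{\zeta(E+\beta E_1)-\nabla\zeta\cdot\Pi\bigr\}=\int\psi\,\bigl\{\rho*(E+\beta E_1)+\dv(\rho*\Pi)\bigr\}.
\]
For large $w$, the functional $\cI$ is comparable to $\cH$. The last bracket is nonnegative, because $|\nabla\rho|\le3\rho/w$. Consequently $\cI$ does not increase when a curve disappears, and in bounding $\cI'$ from above we may replace $\psi_t$ by $\widetilde\psi$. The two identities give
\begin{multline*}
\cI'\le\int\bigl\{b(E+\beta E_1)-\nabla b\cdot\Pi-\zeta gv^2+\beta\zeta\,\partial_tE_1\bigr\}\\
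+\int\bigl\{D^2\zeta(\nabla u,\nabla u)-\bigl(e-\tfrac12\tau v^2\bigr)\Delta\zeta+\cR\cdot\nabla\zeta\bigr\}.
\end{multline*}
Let $\alpha$ be a unit vector orthogonal to $\nabla u$. Since $\xi=p^2-e$, the inequalities \eqref{wineq} yield
\begin{align*}
be+D^2\zeta(\nabla u,\nabla u)-e\Delta\zeta&=(\Delta\zeta-b)\,\xi-(\zeta_{\alpha\alpha}-b)\,p^2\\
&\le-w^{-2}\zeta\xi_--\frac{p^2\zeta_\alpha^2}{4\zeta}+Cw^{-2}(\zeta\xi_++\zeta^2e).
\end{align*}
The term $\nabla b\cdot\Pi$ is at most $Cw^{-3}\zeta E$ in modulus. The remaining terms that contain $b$ or $\Delta\zeta$ are at most $Cw^{-2}\zeta D$. Using \eqref{second} with $\chi=\zeta$, and taking $\beta$ small and $w$ large, we obtain
\begin{equation}\label{I'}
\cI'\le-c\,\mathcal N+Cw^{-3}\cH+\int\cR\cdot\nabla\zeta+Cw^{-2}\int\zeta\xi_++Cw^{-2}\int\zeta^2e,
\end{equation}
where
\[
\mathcal N:=\int\Bigl\{\zeta D+w^{-2}\zeta\xi_-+\frac{p^2\zeta_\alpha^2}\zeta\Bigr\}.
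\]

We estimate the three integrals in \eqref{I'}. By Lemmas~\ref{damp} and~\ref{modica} and by \eqref{qxi},
\[
\int\cR\cdot\nabla\zeta\le C\eta\int\Bigl\{\zeta D+w^{-2}\zeta q^2+\frac{p^2\zeta_\alpha^2}\zeta\Bigr\}\le C\eta\,\mathcal N
\]
and
\[
w^{-2}\int\zeta\xi_+\le w^{-1}\int\zeta q_+^2+w^{-3}\int\zeta p^2\le Cw^{-1}\mathcal N+Cw^{-3}\cH .
\]
For the third, note that by \eqref{M} we have $|z|\ge|z(x)|/2$ on the disc of radius $c\,z(x)^2$ about $x$. Hence
\begin{equation}\label{point}
\psi\,z^6\le C\,\cH\qquad\text{everywhere}.
\end{equation}
As long as $w\cH$ is below a small constant, it follows that $|z|\le1/4$ on the support of $\chi:=(\zeta-1/w)_+$. There $f'(u)\ge2$ and $f(u)^2\ge3z^2$. Testing $G=\Delta u-f(u)$ with $-\chi^2f(u)$ gives
\[
\int\chi^2e\le C\int\bigl(\zeta G^2+w^{-2}\zeta p^2\bigr).
\]
Since $\zeta^2\le2\chi^2+2\zeta/w$, we conclude that $\int\zeta^2e\le C\mathcal N+Cw^{-1}\cH$.

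For small $\eta$ and large $w$, inequality \eqref{I'} therefore becomes $\cI'\le Cw^{-3}\cI$, as long as $w\cH$ is small. Gr\"onwall's lemma and a continuity argument give the bound on $\cH$.

Finally, every point of $K_t$ is joined to $K_{t_0}$ by a continuous space-time path inside the moving set. By \eqref{point}, $u$ does not vanish along this path. So $u>0$ on $K_t$, and \eqref{point} gives the bound on $|u-1|$.
\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem~\ref{main}]
The hypotheses are preserved when $u$ is replaced by $-u$. It is therefore enough to prove \eqref{freeze} on the set $S_\delta$. Assume the conclusions of Proposition~\ref{cores}, with $\delta/2$ in place of $\delta$.

Let $k_j:=2^j$ for $0\le j\le j_*$, where $k_{j_*}$ is the largest dyadic integer not exceeding $n/\log^2n$. Set
\[
a_j:=\frac\ell{20}+\frac{j\,\ell}{60\log L}\le\frac\ell{12},\qquad w_j:=\frac{\ell\,k_j^{2/3}}{\log^3L}.
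\]
Define the times $T_0:=0$, $\ T_j:=t_{k_j}$ for $1\le j\le j_*$, and $T_{j_*+1}:=t_*$. Since $\ell\ge\log^{16}L$, for large $L$ we have $w_0\le w_j\le L$, where $w_0$ is the threshold in Proposition~\ref{avoid}, and
\[
T_{j+1}\le C\ell^2k_j^2\log^6L\le w_j^3 .
\]
On $[T_j,T_{j+1}]$ we apply Proposition~\ref{avoid} to the core $K^{a_j}_t$ with $w=w_j$. Let $\psi_j$ and $\cH_j$ be the corresponding weight and energy.

By \eqref{start} and \eqref{M}, $\cH_0(0)\le CL^2e^{-c\log^2L}$. For $j\ge1$, Proposition~\ref{cores}(i) shows that $K^{a_{j-1}}_{T_j}$ contains the $c\,w_j\log^2L$-neighbourhood of $K^{a_j}_{T_j}$. Hence $\psi_j\le\psi_{j-1}+2e^{-c\log^2L}$ at time $T_j$, and
\[
\cH_j(T_j)\le\cH_{j-1}(T_j)+CL^2e^{-c\log^2L}.
\]
There are $O(\log L)$ steps, and each multiplies the energy by at most a constant. By induction, the hypotheses of Proposition~\ref{avoid} hold at every step, and all the energies are at most $L^Ce^{-c\log^2L}$.

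At time $t_*$, the last core contains $S_{\delta/2}$. We apply Proposition~\ref{avoid} once more, to the stationary set $S_\delta$ with $w=L/\log^2L$, after slightly widening any strip that reduces to a line. The same change of weights shows that the energy at time $t_*$ is again at most $L^Ce^{-c\log^2L}$. Thus $u\to1$ uniformly on $S_\delta$ for $t_*\le t\le L^3/\log^6L$. Undoing the rescaling of time that gave \eqref{norm}, we obtain \eqref{freeze}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The pattern $U$ has horizontal stripes if and only if both signs cross $R$ horizontally. By planar duality, this means that positive cells cross horizontally but not vertically. By Proposition~\ref{known}(a), the probability tends to $W(\lambda)$. Exchanging the two pairs of sides replaces $\lambda$ by $1-\lambda$.

The claim on the widths is Lemma~\ref{wide}. Together with \eqref{freeze}, it shows that, with high probability, $u(\cdot,L^2\log^3L)$ changes sign if and only if $U$ does. For a square, $\lambda=1/2$ and $W(1/2)=\frac14-\frac{\sqrt3}{4\pi}\log\frac{27}{16}$; see \cite{Mai,BKR}.
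\end{proof}

\section{Comparison with the parabolic case}\label{comp}
For \eqref{par}, the comparison principle improves the time $w^3$ of Proposition~\ref{avoid} to $e^{cw}$, which is the time scale of one-dimensional metastability. Here $-1\le u\le1$. Let $\Phi$ be the monotone standing front,
\[
\Phi''=f(\Phi),\qquad\Phi(0)=0,\qquad\Phi(\pm\infty)=\pm1 .
\]
The following barrier combines those of \cite{ESS} and \cite{FM}.

\begin{lem}\label{barrier}
Let $F$ satisfy \eqref{hypF}. There exist $\epsilon_0,c>0$ such that the following holds for all large $w$. If $K_t$ is a moving set and $u(\cdot,t_0)\ge1-\epsilon_0$ on the $w$-neighbourhood of $K_{t_0}$, then
\[
u(\cdot,t)\ge1-\epsilon_0e^{-c(t-t_0)}-2e^{-2cw}\quad\text{on }K_t,\qquad t_0\le t\le t_0+e^{cw}.
\]
\end{lem}

\begin{proof}
Let $t_0=0$ and $A:=\sqrt{F''(1)}$. Choose $\epsilon_0$ and $c<A/8$ so that $f'\ge2c$ within distance $4\epsilon_0$ of $\pm1$. Let $\langle r\rangle$ be a smooth even function, nondecreasing on $[0,\infty)$, nonnegative, and equal to $r$ for $r\ge1$. Set
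\[
V(r,t):=\Phi\bigl(y(t)-\langle r\rangle\bigr)-\epsilon(t),\qquad\epsilon(t):=\epsilon_0e^{-ct}+e^{-2cw},\qquad y(t):=\frac w2-B\int_0^t\epsilon .
\]
For fixed $B$, large $w$ and $t\le e^{cw}$, we have $y\ge w/4$. Hence
\[
V_t-V_{rr}+f(V)\le-B\epsilon\,\Phi'+c\epsilon+f(\Phi-\epsilon)-f(\Phi)+Ce^{-Aw/4}.
\]
The last term is $o(\epsilon)$ as $w\to\infty$. Where $|\Phi|\ge1-2\epsilon_0$, we have $f(\Phi-\epsilon)-f(\Phi)\le-2c\epsilon$. Elsewhere $\Phi'$ is bounded below. So the right-hand side is negative if $B$ is large.

By \eqref{heat}, $\underline u:=V(d,t)$ is a weak subsolution of \eqref{par} that can only jump down. At $t=0$, it is at most $1-\epsilon_0$ everywhere, and at most $-1$ where $d\ge w$. Testing with $(\underline u-u)_+$ shows that $\underline u\le u$. Evaluating at $d=0$ gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
As before, it suffices to prove \eqref{freeze} on $S_\delta$, assuming the conclusions of Proposition~\ref{cores} with $\delta/2$ in place of $\delta$.

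(i) We first show that $u(\cdot,t_*)\ge1-\epsilon_0$ on $K^{\ell/12}_{t_*}$. If $\ell\ge\log^2L$, this follows from \eqref{start} and Lemma~\ref{barrier}, applied to $K^{\ell/20}_t$ with $w=\ell/100$.

If $\ell<\log^2L$, choose a dyadic $k$ comparable to $\log^3L$. Then
\[
t_k\le\log^{13}L\le e^{c\ell/100},
\]
provided $\ell\ge C\log\log L$ with $C$ large. The same application of the lemma gives $u(\cdot,t_k)\ge1-\epsilon_0$ on $K^{\ell/20}_{t_k}$. By Proposition~\ref{cores}(i), this set contains the $\log^2L$-neighbourhood of $K^{\ell/12}_{t_k}$. A second application, to $K_t^{\ell/12}$ with $w=\log^2L$, reaches the time $t_*$.

Since $K^{\ell/12}_{t_*}\supset S_{\delta/2}$, a last application, to the stationary set $S_\delta$ with $w=\delta L/4$, proves \eqref{freeze}.

(ii) The function $f$ is H\"older continuous and $f'$ is bounded below, so \eqref{par} has a unique classical solution and the comparison principle holds. The front is of class $C^2$ and reaches $\pm1$ at $\pm r_0$, where $r_0=\int_0^1(2F)^{-1/2}<\infty$. By \eqref{heat}, the function $\Phi(r_0+1-d)$ is a subsolution for every moving set. It equals $1$ on $K_t$, and $-1$ where $d\ge2r_0+1$.

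If $\ell\ge100(2r_0+1)$, then \eqref{start} gives $u=1$ on $K^{\ell/20}_t$ for all $t$. In particular, $u(\cdot,t_*)=1$ on $S_{\delta/2}$. The same subsolution, built on $S_\delta$, shows that $u=1$ on $S_\delta$ for all $t\ge t_*$.
\end{proof}

\end{document}
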